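\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[equation]{Condition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\del}{\partial}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Hartogs' Radii and the Levi Problem for\\
Smoothly Bounded Domains in Singular Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Stein space, or a ramified Riemann domain over $\C^n$, with
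arbitrary singularities. Let $\Omega\Subset X$ have a $C^1$ boundary which is
transversal to the limits of the tangent spaces of $X$. We prove that
{\em $\Omega$ is Stein if and only if it is pseudoconvex at the non-singular
points of $X$}. For a $C^2$ boundary this is Levi's original condition.
The main step is a version of Oka's lemma on a singular space, obtained by
weighting the Hartogs radii of nearby unramified sheets with a discriminant.
It also shows that $\Omega$ is locally hyperconvex.
Transversality cannot be dropped: we construct a locally Stein, non-Stein
domain with $C^\infty$ boundary in a normal Stein space.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}
Levi asked whether a smoothly bounded domain with semipositive Levi form is a
domain of holomorphy. The same question for a pseudoconvex domain with
arbitrary boundary is Hartogs' inverse problem (see \cite{nog2} for the
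distinction and the history). Oka \cite{oka} solved both for unramified
Riemann domains over $\C^n$. His proof starts from the fact that minus the
logarithm of Hartogs' radius is plurisubharmonic, and in \cite{oka}, \S23 he
named the loss of this tool as the obstacle in the ramified case.

Hartogs' inverse problem has a negative answer in the presence of
ramification or singularities. Forn{\ae}ss \cite{forn} found a locally Stein,
non-Stein ramified domain over $\C^2$. Kusakabe and Ohsawa \cite{ko} recently
found a locally Stein, non-Stein, relatively compact open subset of a normal
Stein space. What remains is to find geometric conditions for a positive
answer. Noguchi \cite{nog1} gave such conditions for a non-singular, finitely
sheeted domain. He assumed a global frame of closed holomorphic $1$-forms,
used it to define a substitute for Hartogs' radius, and imposed a localization
property on that substitute.

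This paper deals with Levi's own problem, for smooth boundaries, in a space
$X$ with singularities. A relatively compact, locally Stein domain is known to
be Stein if $X$ is a non-singular Riemann domain (Elencwajg \cite{el} with
\cite{an}; cf.\ \cite{nog1}), or a Stein space with isolated singularities
(Andreotti--Narasimhan \cite{an}). For arbitrary singularities, the classical
positive results assume that suitable plurisubharmonic functions already exist
near the singular boundary points. Narasimhan \cite{nar} assumes strictly
plurisubharmonic defining functions, and Col\c{t}oiu--Mihalache \cite{cm}
assume local bounded exhaustion functions. For other partial results see
\cite{fn}, \cite{cd} and the survey \cite{col}.

We construct such functions from pseudoconvexity at the non-singular points
alone (Theorems \ref{okalem} and \ref{hyp}). In $\C^n$ this is done by
translating the domain across its boundary (Kerzman--Rosay \cite{kr},
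Demailly \cite{dem}). At a singular point there is in general no holomorphic
vector field which crosses the boundary. We use instead Hartogs' radii of
unramified sheets lying near the given point, and select the sheet by
maximizing a weight built from a discriminant. The only hypothesis on the
position of the boundary is a transversality condition (Cond\,T, \ref{condt}),
which is automatic on a manifold. Under it we solve the Levi problem for Stein
spaces and ramified Riemann domains, with no restriction on the dimension, the
singularities or the ramification (Theorem \ref{main}). Without it the answer
is negative, even for $C^\infty$ boundaries (Theorem \ref{counter}).

Our hypotheses require the space to extend beyond the boundary of the domain.
So we do not treat ideal boundaries at which the ramification accumulates, and
our results do not contain those of \cite{nog1}.

The positive results are proved in \S2. The counter-example is in \S3.

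\subsection{Main results}

\subsubsection{Smooth boundaries}
Throughout, $X$ is a reduced complex space of pure dimension $n\ge1$ with
countable topology, $X_\reg$ is its non-singular part, and $\Omega\subset X$
is open.

\begin{defn}\label{smooth}
Let $1\le k\le\infty$. We say that $\del\Omega$ is {\em of class $C^k$} at
$p\in\del\Omega$ if a neighborhood $U$ of $p$ is embedded as an analytic
subset of an open set of $\C^N$, on which there is a real $C^k$ function $r$
such that $\Omega\cap U=\{x\in U: r(x)<0\}$ and $dr(p)$ is not zero on the
Zariski tangent space of $X$ at $p$.

We say that $\Omega$ is {\em pseudoconvex at the non-singular points} if every
point of $\del\Omega\cap X_\reg$ has a neighborhood whose intersection with
$\Omega$ is Stein.
\end{defn}

\begin{cond}[Cond\,T]\label{condt}
The boundary is of class $C^1$ at $p$, and $r$ can be chosen so that $dr(p)$
is not zero on any limit of tangent spaces $T_{x_j}X$ with $x_j\in X_\reg$,
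$x_j\to p$.
\end{cond}

\begin{rmk}
Cond\,T holds whenever the hypersurface $\{r=0\}$ is transversal to a Whitney
stratification of $X$, since each such limit contains the tangent space of the
stratum through $p$. By Sard's theorem it therefore holds at all boundary
points of almost every sublevel set of any $C^\infty$ function on $X$.
\end{rmk}

\subsubsection{Oka's lemma on a singular space}
Near $p$ we write $d_\Omega(x)$ for the distance from $x$ to
$X\setminus\Omega$ in the given local embedding. Another embedding changes
$d_\Omega$ near $p$ by a factor bounded above and below. Oka's lemma in $\C^n$
says that $-\log d_\Omega$ is plurisubharmonic. The case $s=0$ of the
following theorem replaces it.

\begin{thm}\label{okalem}
Let $\Omega$ be pseudoconvex at the non-singular points and satisfy Cond\,T at
$p\in\del\Omega$. For every $0<\theta<1$ there are a neighborhood $U$ of $p$
and constants $C,s_0>0$ with the following property. For every $0\le s\le s_0$
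there is a continuous plurisubharmonic function $\Phi_s$ on $\Omega\cap U$
such that
\[
(1-\theta)\log\frac1{\max\{d_\Omega,s\}}-C\ \le\ \Phi_s\ \le\
\log\frac1{\max\{d_\Omega,s\}}+C .
\]
\end{thm}

We deduce local hyperconvexity, with the rate which Demailly \cite{dem}
obtained for Lipschitz domains in $\C^n$.

\begin{thm}\label{hyp}
Under the same assumptions there are a neighborhood $U$ of $p$ and a
continuous plurisubharmonic function $\psi$ on $\Omega\cap U$ such that
\[
-\frac{1}{|\log d_\Omega|}\ \le\ \psi\ \le\ -\frac{1}{40\,|\log d_\Omega|}.
\]
\end{thm}

\subsubsection{The Levi problem}
Our main result is the following.

\begin{thm}\label{main}
Let $\pi:X\to\C^\nu$ be a holomorphic map with discrete fibers. Let
$\Omega\subset X$ be an open set such that $\pi|_{\bar\Omega}$ is proper and
Cond\,T holds at every point of $\del\Omega$. Then $\Omega$ is Stein if and
only if it is pseudoconvex at the non-singular points.
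\end{thm}

Local Steinness at the singular boundary points is part of the conclusion.
The theorem applies to every relatively compact open subset of a possibly
singular ramified Riemann domain, provided that Cond\,T holds. In a Stein
space relative compactness is not needed, since such a space has a proper
holomorphic map to some $\C^\nu$. By the Levi--Oka theorem in $\C^n$ we obtain:

\begin{cor}
Let $\Omega$ be an open subset of a Stein space $X$, or a relatively compact
open subset of a ramified Riemann domain $X$ over $\C^n$. Assume that
$\del\Omega$ is of class $C^2$ and satisfies Cond\,T everywhere. Then $\Omega$
is Stein if and only if the Levi form of $\del\Omega\cap X_\reg$ is
semipositive.
\end{cor}

Smoothness without Cond\,T is not enough, even if local Steinness is assumed
at all points.

\begin{thm}\label{counter}
There are a normal Stein space $X$ of dimension $5$, non-singular outside a
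curve $\Sigma$, and a $C^\infty$ function $r$ on $X$ such that
$\Omega=\{r<0\}$ has the following properties:
\begin{enumerate}
\item $\Omega\Subset X$, $\del\Omega=\{r=0\}$, and $dr$ is not zero on the
Zariski tangent space at any point of $\del\Omega$;
\item $\del\Omega\setminus\Sigma$ is strictly pseudoconvex, and $\Omega$ is
locally Stein at every point of $X$;
\item $\Omega$ is not Stein.
\end{enumerate}
\end{thm}

\section{Proofs}

Besides Oka's lemma in $\C^n$ we use the following known results.
\begin{enumerate}
\item[(A)] (Andreotti--Narasimhan \cite{an}.) A complex space which has a
holomorphic map to $\C^\nu$ with discrete fibers and a continuous
plurisubharmonic exhaustion function is Stein.
\item[(B)] (Bishop; see \cite{chi}, \S\S15, 16.) A sequence of purely
$n$-dimensional analytic sets with locally uniformly bounded volume has a
subsequence which converges as currents to a positive holomorphic $n$-chain,
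and locally in the Hausdorff sense to the support of this chain.
\item[(C)] (Cartan; see \cite{gr}, Chap.\ II, \S D.) Let $g_1,\dots,g_l$ be
holomorphic germs at $0$ and let $W$ be a neighborhood of $0$. There are a
smaller neighborhood $W'$ and a constant $C$ such that
$|f|\le C\sup_W|f|\cdot\max_i|g_i|$ on $W'$ for every $f\in\O(W)$ whose germ
lies in the ideal $(g_1,\dots,g_l)$.
\item[(D)] (Forn{\ae}ss--Narasimhan \cite{fn}, Theorem 5.3.1.) An upper
semicontinuous function on a complex space is plurisubharmonic if its
pull-back by every holomorphic disk is subharmonic.
\end{enumerate}

\subsection{Projections and the weight}\label{weight}
In this subsection only the germ of $X$ at $p$ and the covector $dr(p)$ are
used. The constants $c,C,\dots$ depend only on these data and on the
coordinates.

Let $p=0\in\C^N$, where we may assume $N>n$. Write $dr(0)=\Re w$ with a
complex linear form $w$. By Cond\,T and the compactness of the Grassmannian,
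\begin{equation}\label{trans}
\|w|_{T_yX}\|\ge c>0\qquad\hbox{for all $y\in X_\reg$ near $0$.}
\end{equation}
In particular $X\cap\{w=0\}$ has dimension $n-1$ at $0$. Hence there are
linear coordinates $z=(w,z',z'')\in\C\times\C^{n-1}\times\C^{N-n}$ and $R_0>0$
such that $X\cap\{w=0,\ z'=0,\ |z''|\le R_0\}=\{0\}$. For an
$(n-1)\times(N-n)$ matrix $a$ we put
\[
\pi_a(z)=(w,\ z'+az'')\in\C^n .
\]
We use Euclidean norms for vectors, and $|a|$ is the largest modulus of an
entry of $a$. The map $(y,a)\mapsto(\pi_a(y),a)$, for $y\in X$ with
$|y''|<R_0$, is a finite branched covering over a neighborhood of $(0,0)$.
Let $m$ be its degree. After multiplying $z'$ by a large constant, we may take
this neighborhood to be $\{|\zeta|<c\}\times\{|a|<4\}$. If a fiber consists of
$m$ distinct points, then these points lie in $X_\reg$ and $\pi_a|_X$ is
locally biholomorphic at each of them.

For small $x\in\C^N$ and $b=(b_1,\dots,b_n)\in\C^n$, let $y_1,\dots,y_m$ be the
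fiber of $\pi_a$ over $\pi_a(x)+b$, listed with multiplicities. For $t\ge0$ put
\[
G(x,t,b,a)=\prod_{i}(t+|x-y_i|)\prod_{i\ne k}|y_i-y_k| .
\]
For $t>0$ and a point $y$ of this fiber we define the {\em weight}
\begin{equation}\label{defE}
E=E(x,t,b,a,y)=\frac{t}{t+|x-y|}\,G(x,t,b,a).
\end{equation}
The denominator cancels one factor of $G$. Therefore, near an unramified
fiber and for fixed $(t,b,a)$, {\em the function $\log E$ is plurisubharmonic
in $x$ on each sheet.} The weight is small if the fiber is nearly ramified or
if $y$ is far from $x$.

To estimate $G$ we introduce the polynomial in $\lambda\in(\C^N)^*$
\[
F(x,\tau,b,a)(\lambda)=\prod_i\bigl(\tau+\lambda(x-y_i)\bigr)
\prod_{i\ne k}\lambda(y_i-y_k),\qquad\tau\in\C .
\]
It is symmetric in the $y_i$. So $F$ is a holomorphic function of
$(x,\tau,b,a)$ with values in a finite-dimensional space, and
$F(0,\cdot,\cdot,\cdot)\not\equiv0$. For polynomials of bounded degree the
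norm of a product is comparable to the product of the norms. Hence
\begin{equation}\label{FG}
C^{-1}G(x,|\tau|,b,a)\le\|F(x,\tau,b,a)\|\le C\,G(x,|\tau|,b,a).
\end{equation}
We compare the weight with the continuous function
\[
S(x,t)=\max\{\|F(x,\tau,b,a)\|:\ |\tau|\le t,\ |b|\le t,\ |a|\le1\}.
\]
By \eqref{FG} there is a constant $C_0$ such that
\begin{equation}\label{upper}
E\le G\le C_0\,S(x,t)\qquad(|b|\le t,\ |a|\le1).
\end{equation}

\begin{lem}\label{doub}
There are $q,C>0$ such that for all small $x$ and all small $0<t\le t'$,
\begin{gather}
C^{-1}t^q\le S(x,t)\le C,\qquad S(x,t)\le S(x,t')\le(t'/t)^qS(x,t),
\label{d1}\\
\|F(x,\tau,b,a)\|\le C\,S(x,t)\qquad(|\tau|\le2t,\ |b|\le2t,\ |a|\le2).
\label{d2}
\end{gather}
\end{lem}

\begin{proof}
The function $\log S(x,t)$ is increasing and convex in $\log t$. Fix a small
$t_1>0$. For $x$ near $0$, the numbers $S(x,t_1)$ and $S(x,2t_1)$ are bounded
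above and away from zero. So the slope is uniformly bounded for $t\le t_1$,
which gives \eqref{d1}.

Expand $F=\sum_\alpha F_\alpha(x,\tau,b)a^\alpha$. Then
$\|F_\alpha\|\le C3^{-|\alpha|}$ on a fixed neighborhood of the origin. The
ideal generated by the germs of the components of all $F_\alpha$ is generated
by those with $|\alpha|\le l$, for some $l$. By (C), on a smaller neighborhood
which does not depend on $\alpha$,
\[
\|F_\alpha\|\le C3^{-|\alpha|}\max_{|\alpha'|\le l}\|F_{\alpha'}\| .
\]
With Cauchy's inequalities this gives
$\max_{|a|\le2}\|F\|\le C\max_{|a|\le1}\|F\|$ for each small $(x,\tau,b)$.
Now \eqref{d2} follows from \eqref{d1} with $t'=2t$.
\end{proof}

The next lemma finds a sheet of large weight at every point of $X$ and every
scale, with $b$ almost parallel to the boundary.

\begin{lem}\label{exist}
There are $\gamma_0,\delta_0>0$ with the following property. For all $x\in X$
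near $0$, all small $t>0$ and all $0\le\delta\le\delta_0$, there is $(b,a,y)$
such that
\[
|b|\le t,\qquad\Re b_1=-\delta t,\qquad|a|\le1,\qquad E\ge\gamma_0S(x,t).
\]
\end{lem}

\begin{proof}
Suppose not. Then there are $x_j\to0$ in $X$, $t_j\to0$ and $\delta_j\to0$
such that the maximum of $E/S(x_j,t_j)$ under the first three constraints
tends to $0$.

The sets $X_j=(X-x_j)/t_j$ contain $0$. By Lelong's monotonicity formula they
have uniformly bounded volume in each ball. By (B) we may assume that they
converge to a positive chain, whose support $Y\subset\C^N$ has pure dimension
$n$ and contains $0$. With $\omega=dd^c|z|^2$, \eqref{trans} gives
\[
[X_j]\wedge dd^c|w|^2\wedge\omega^{n-1}\ge c\,[X_j]\wedge\omega^n .
\]
This inequality passes to the limit. So $w$ is constant on no component of
$Y$, and $Y\cap\{w=0\}$ has dimension $n-1$. The spaces $\ker\pi_a$ with
$|a|<1$ form an open set of subspaces of codimension $n-1$ in $\{w=0\}$.
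Hence $0$ is isolated in $Y\cap\ker\pi_{a_0}$ for some $|a_0|<1$.

Take a ball $B$ about $0$, of radius at most $1$, such that
$Y\cap\del B\cap\ker\pi_{a_0}=\emptyset$. There are $0<\kappa<1$ and a
neighborhood $A\subset\{|a|<1\}$ of $a_0$ such that $|\pi_a|\ge\kappa$ on
$X_j\cap\del B$ for $a\in A$ and large $j$. Then $\pi_a$ maps
$X_j\cap B\cap\{|\pi_a|<\kappa\}$ properly, with finite fibers, to the ball of
radius $\kappa$ in $\C^n$. The source contains $0$ and has dimension $n$, so
this map is onto.

By \eqref{d2} we may also assume that
$F(x_j,t_j\tau,t_j\beta,a)/S(x_j,t_j)$ converges locally uniformly on
$\{|\tau|,|\beta|,|a|<2\}$ to a holomorphic map $F_\infty(\tau,\beta,a)$. The
maximum of $\|F_\infty\|$ on $\{|\tau|,|\beta|,|a|\le1\}$ is $1$. Since $G$ is
increasing in $t$, \eqref{FG} shows that $F_\infty(1,\cdot,\cdot)\not\equiv0$.
A non-zero holomorphic map cannot vanish on an open piece of a real
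hyperplane. So there are $a\in A$ and $\beta$ with
\[
|\beta|<\kappa,\qquad\Re\beta_1=0,\qquad F_\infty(1,\beta,a)\ne0 .
\]
Put $b=t_j(\beta-\delta_je_1)$, where $e_1=(1,0,\dots,0)$. For large $j$ the
surjectivity above gives $y\in X$ with $\pi_a(y)=\pi_a(x_j)+b$ and
$|y-x_j|\le t_j$. Then $E\ge G/2$, so $E/S(x_j,t_j)$ stays away from $0$.
This is a contradiction.
\end{proof}

Conversely, every sheet of large weight is a graph of bounded slope over a
ball of radius comparable to $t$.

\begin{lem}\label{sheet}
For every $\gamma>0$ there are $M,\kappa>0$ with the following property. Let
$x$ and $t>0$ be small, $|b|\le t$, $|a|\le1$ and $E\ge\gamma S(x,t)$. Put
$\zeta=\pi_a(x)+b$. Then $\pi_a|_X$ has a holomorphic local inverse
$\sigma:B(\zeta,\kappa t)\to X_\reg$ such that
\[
\sigma(\zeta)=y,\qquad|\sigma-x|\le Mt,\qquad\|d\sigma\|\le M .
\]
\end{lem}

\begin{proof}
By \eqref{defE} and \eqref{upper} we have $|y-x|\le M_1t$ with
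$M_1=C_0/\gamma$. By \eqref{FG}, $\|F(x,t,b,a)\|\ge c\gamma S(x,t)$. Hence
\eqref{d2} and Cauchy's inequalities give $\kappa_1=\kappa_1(\gamma)>0$ such
that
\begin{equation}\label{nonzero}
F(x,t,b',a')\ne0\qquad(|b'-b|\le2\kappa_1t,\ |a'-a|\le\kappa_1).
\end{equation}
All these fibers are unramified. In particular there is an inverse branch
$\sigma$ of $\pi_a$ on $B(\zeta,\kappa_1t)$ with $\sigma(\zeta)=y$.

Let $\tilde y$ be a value of $\sigma$ with $|\tilde y-x|\le2M_1t$. Put
$\kappa_2=\min\{\kappa_1,\kappa_1/(2NM_1)\}$. If $|a'-a|\le\kappa_2$, then
$b'=\pi_{a'}(\tilde y-x)$ satisfies $|b'-b|\le2\kappa_1t$. The point $\tilde y$
lies in the fiber of $\pi_{a'}$ over $\pi_{a'}(x)+b'$. So, by \eqref{nonzero},
$\pi_{a'}$ is injective on $T_{\tilde y}X$.

It follows that every $v=(0,v',v'')\in T_{\tilde y}X$ satisfies
$|v'+av''|\ge\kappa_2|v''|$. Otherwise a rank one change of $a$, of size less
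than $\kappa_2$, would put $v$ in the kernel. Thus $|v|\le C|\pi_a(v)|$ on
$T_{\tilde y}X\cap\ker w$, where $C$ now depends on $\gamma$. By \eqref{trans}
there is $v_0\in T_{\tilde y}X$ with $w(v_0)=1$ and $|v_0|\le1/c$. For any
$v\in T_{\tilde y}X$ we apply the last estimate to $v-w(v)v_0$. Since
$|w(v)|\le|\pi_a(v)|$, we get $|v|\le M_2|\pi_a(v)|$ with $M_2=M_2(\gamma)$.

So $\|d\sigma\|\le M_2$ wherever $|\sigma-x|\le2M_1t$. Integrating along radii
from $\zeta$, we see that both inequalities hold on $B(\zeta,\kappa t)$ for
$\kappa=\min\{\kappa_1,M_1/M_2\}$.
\end{proof}

\subsection{Proof of Theorem \ref{okalem}}
{\bf (a)} {\em Constants.} Let $M,\kappa$ be given by Lemma \ref{sheet} for
$\gamma=\gamma_0/3$. Choose $\delta,\eta>0$ such that
\begin{equation}\label{const}
\delta\le\min\Bigl\{\delta_0,\frac{\kappa}{12}\Bigr\},\qquad
\eta q\le\min\Bigl\{\theta,\frac1{12}\Bigr\},\qquad
\eta\Bigl(1+\log\frac{C_0}{\gamma_0}\Bigr)<\frac{\log2}{4}.
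\end{equation}
Then choose $\epsilon>0$ so small that $M\epsilon<1$, $M\epsilon<\delta$ and
$|\log(1\pm M\epsilon/\delta)|\le\eta/4$. Since $r$ is of class $C^1$, on a
small ball about $0$ we have
\begin{equation}\label{flat}
|r(z)-r(\tilde z)-\Re w(z-\tilde z)|\le\epsilon|z-\tilde z| .
\end{equation}
Finally take $U$ and $s_0$ so small that \S\ref{weight} and \eqref{flat} apply
to all points and scales which occur below.

Fix $0\le s\le s_0$. For $x\in\Omega\cap U$ put $D=-r(x)>0$ and
$R=\max\{D,s\}$. Let $y$ be a point of the fiber of $\pi_a$ over $\pi_a(x)+b$.
We call $(t,b,a,y)$ {\em admissible} for $x$ if
\begin{gather}
\delta t\ge s,\qquad|b|\le t,\qquad\Re b_1=-\delta t,\qquad|a|\le1,
\label{ad1}\\
R/4\le\delta t\le4R,\qquad E\ge\gamma S(x,t).\label{ad2}
\end{gather}
The conditions \eqref{ad1} do not involve $x$. By Lemma \ref{exist}, every $t$
allowed by these inequalities occurs in an admissible quadruple with
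$E\ge\gamma_0S(x,t)$. When $x$ runs through a compact subset of
$\Omega\cap U$, the admissible $(x,t,b,a,y)$ form a compact set.

\smallskip
{\bf (b)} {\em Hartogs' radius.} For an admissible quadruple take $\zeta$ and
$\sigma$ from Lemma \ref{sheet}, and put
\[
h=\sup\{\varrho>0:\ \sigma(\zeta+\tau e_1)\in\Omega
\hbox{ for all }|\tau|<\varrho\}.
\]
We have $w(\sigma(\zeta+\tau e_1)-x)=b_1+\tau$. So \eqref{flat} gives
\[
\bigl|r(\sigma(\zeta+\tau e_1))+D+\delta t-\Re\tau\bigr|\le M\epsilon t
\qquad(|\tau|<\kappa t).
\]
Since $D+\delta t+M\epsilon t\le6\delta t\le\kappa t/2$, we conclude that
$y\in\Omega$ and
\begin{equation}\label{hest}
|h-(D+\delta t)|\le M\epsilon t,\qquad0<h\le\kappa t/2 .
\end{equation}

The open set $\sigma^{-1}(\Omega)\subset B(\zeta,\kappa t)$ is pseudoconvex,
because $\sigma$ is a chart of $X_\reg$. The number $h$ is its Hartogs radius
at $\zeta$ in the direction $e_1$. By Oka's lemma, $-\log h$ is a
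plurisubharmonic function of the base point $\zeta$.

Moreover $h$ depends continuously on all the data. Indeed, by \eqref{flat} and
$M\epsilon<1$, the function $r(\sigma(\zeta+\tau e_1))$ is strictly increasing
in $\Re\tau$. So $h$ is the distance from $\tau=0$ both to the set where this
function is $\ge0$ and to the set where it is $>0$. The first distance is
lower semicontinuous in the data, and the second is upper semicontinuous.

We also get
\begin{equation}\label{dist}
C^{-1}D\le d_\Omega(x)\le CD .
\end{equation}
The left inequality holds because $r$ is Lipschitz. For the right one take
$s=0$ and $\delta t=D$. By \eqref{hest}, $\sigma$ takes a value outside
$\Omega$, and this value lies within $Mt=MD/\delta$ of $x$.

\smallskip
{\bf (c)} {\em The function.} We define
\[
u=-2\log h+\log t+\eta\log E,\qquad\Phi_s(x)=\max u,
\]
where the maximum is taken over the quadruples admissible for $x$. By
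compactness it is attained, and $\Phi_s$ is upper semicontinuous. Put
\[
g(t)=-2\log(D+\delta t)+\log t+\eta\log S(x,t).
\]
By \eqref{hest} and the choice of $\epsilon$,
\begin{equation}\label{ug}
\Bigl|u-g(t)-\eta\log\frac{E}{S(x,t)}\Bigr|\le\frac\eta2 .
\end{equation}
For admissible data $\gamma\le E/S\le C_0$, and both $t$ and $D+\delta t$ are
comparable to $R$. Hence \eqref{d1} gives
\[
(1-\eta q)\log\frac1R-C\le\Phi_s(x)\le\log\frac1R+C,
\]
with $C$ independent of $x$ and $s$. Together with \eqref{dist} this is the
required estimate.

\smallskip
{\bf (d)} {\em Claim. At a maximizing quadruple the inequalities \eqref{ad2}
are strict.}

Compare the maximizer with the quadruple which Lemma \ref{exist} gives for the
same $t$. By \eqref{ug} we get $E/S\ge\gamma_0/e>\gamma$. Comparing instead
with the quadruple for another allowed value $t'$, and using \eqref{upper} and
\eqref{const}, we get
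\begin{equation}\label{gap}
g(t')-g(t)\le\eta\Bigl(1+\log\frac{C_0}{\gamma_0}\Bigr)<\frac{\log2}4 .
\end{equation}
By \eqref{d1}, the slope of $g$ as a function of $\log t$ lies between
\[
\frac{D-\delta t}{D+\delta t}\qquad\hbox{and}\qquad
\frac{D-\delta t}{D+\delta t}+\frac1{12}.
\]
So it is at most $-1/4$ for $\delta t\ge2D$, and at least $1/3$ for
$\delta t\le D/2$. If $\delta t=4R$, then $t'=t/2$ is allowed and contradicts
\eqref{gap}. If $\delta t=R/4$, then $s\le R/4$ and so $R=D$. In that case
$t'=2t$ is allowed and contradicts \eqref{gap}. The claim is proved.

\smallskip
{\bf (e)} {\em Plurisubharmonicity.} Let $(t,b,a,y)$ be a maximizer for $x_0$,
with branch $\sigma$. For $x$ near $x_0$ keep $(t,b,a)$ fixed and put
$y(x)=\sigma(\pi_a(x)+b)$. By (d), this quadruple is admissible for $x$. The
corresponding function $u(x)$ is continuous. It is plurisubharmonic by (b) and
the observation after \eqref{defE}. We have
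\[
\Phi_s\ge u\quad\hbox{near }x_0,\qquad\Phi_s(x_0)=u(x_0).
\]
Thus $\Phi_s$ is lower semicontinuous, and hence continuous. Along every
holomorphic disk it satisfies the sub-mean value inequality on all
sufficiently small circles about each point. By (D) it is plurisubharmonic.
\qed

\subsection{Proof of Theorem \ref{hyp}}
We glue the functions $\Phi_s$ along a sequence of scales. Such a passage from
bounded barriers to a bounded exhaustion is in the spirit of Demailly
\cite{dem} and Chen \cite{chen}.

Apply Theorem \ref{okalem} with $\theta=1/40$. Put $L=-\log d_\Omega$,
$s_k=\exp(-2^k)$ and $v_k=2^{-k}\Phi_{s_k}-11/10$. There is $k_0$ such that
\[
\Bigl|v_k+\frac{11}{10}-\min\{2^{-k}L,1\}\Bigr|\le\frac1{20}\qquad(k\ge k_0).
\]
Hence $v_k\le-1/20$ everywhere, $v_k\ge-3/20$ where $L\ge2^k$, and
$v_k\le-11/20$ where $L=2^{k-1}$. Shrink $U$ so that $L>2^{k_0}$, and put
\[
\psi(x)=\max\{2^{-k}v_k(x):\ k\ge k_0,\ 2^{k-1}\le L(x)\}.
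\]
Where $L=2^{k-1}$, the $k$-th term is at most $-\frac{11}{20}2^{-k}$, while
the preceding term is at least $-\frac{6}{20}2^{-k}$. So $\psi$ is locally the
maximum of a fixed finite family of continuous plurisubharmonic functions.
Where $2^{k-1}\le L<2^k$ we have
\[
-\frac1L\le-\frac{6}{20}\,2^{-k}\le\psi\le-\frac1{20}\,2^{-k}\le-\frac1{40L}.
\]
\qed

\subsection{Proof of Theorem \ref{main}}
A Stein open set is locally Stein, so the condition is necessary. We prove the
converse by the usual patching of functions with bounded differences.

For $p\in\del\Omega$ take $U_p$ and $\psi$ from Theorem \ref{hyp}, and put
$\varphi_p=-\log(-\psi)$. This function is continuous and plurisubharmonic on
$\Omega\cap U_p$. We may assume that it is non-negative, and it satisfies
\begin{equation}\label{loglog}
\varphi_p=\log|\log d_\Omega|+O(1).
\end{equation}
For $p\in\Omega$ put $U_p=\Omega$ and $\varphi_p=0$.

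Since $\pi$ has discrete fibers, each $p\in\bar\Omega$ has a neighborhood
$U_p'\Subset U_p$ which $\pi$ maps properly into a ball $B_p$ about $\pi(p)$
of radius at most $1$. Take $\chi_p\in C_0^\infty(B_p)$ with $\chi_p\ge0$ and
$\chi_p=1$ near $\pi(p)$. Then $\chi_p\circ\pi$, restricted to $U_p'$, has
compact support. Since $\pi|_{\bar\Omega}$ is proper, we can select points
$p_j$ so that the balls $B_j$ are locally finite and the interiors of the sets
$U_j'\cap\{\chi_j\circ\pi=1\}$ cover $\bar\Omega$.

By \eqref{loglog}, $\varphi_i-\varphi_j$ is bounded on
$\Omega\cap U_i'\cap U_j'$. For each $i$ only finitely many of these sets are
non-empty. Let $K_i>0$ exceed all the corresponding bounds, and put
\[
\varphi(x)=\max\{\varphi_j(x)+K_j\chi_j(\pi(x)):\ x\in U_j'\},
\qquad x\in\Omega .
\]
Near a point of $\Omega\cap\del U_j'$, the $j$-th term is smaller than a term
with $\chi_i\circ\pi=1$. So $\varphi$ is locally the maximum of a fixed finite
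family. Choose a smooth convex increasing function $\Lambda$, tending to
$\infty$, such that $\Lambda(|z|^2)+K_j\chi_j(z)$ is plurisubharmonic on
$\C^\nu$ for every $j$. Then $\varphi+\Lambda(|\pi|^2)$ is continuous and
plurisubharmonic on $\Omega$. It is an exhaustion function by \eqref{loglog}
and the properness of $\pi|_{\bar\Omega}$. By (A), $\Omega$ is Stein. \qed

\section{Examples and the role of Cond\,T}

\subsection{Examples}
{\bf (a)} Let $X=\{z_3^2=z_1z_2\}$, a two-sheeted domain over $\C^2$, and let
$dr(0)=\Re w$. Cond\,T holds at $0$ exactly when the plane $\{w=0\}$ is not
tangent to the cone along a line. So the boundary need not be transversal to
the singular locus. In the same way, in $X\times\C^l$ it may contain an open
piece of the singular locus. In these examples no holomorphic vector field
crosses the boundary at the origin.

{\bf (b)} Some boundary condition is needed even for local Steinness. The
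complement of the vertex in the cone of (a) is pseudoconvex at the
non-singular points, but it is not locally Stein.

\subsection{Proof of Theorem \ref{counter}}
The construction combines several known ideas. Domains in cones go back to
Grauert \cite{gra}. The identification of $(\C^*)^2$ with an affine line
bundle over an elliptic curve is Serre's. Non-Stein bundles with monomial
monodromy are due to C{\oe}ur\'e--Loeb \cite{cl}; see also Zaffran \cite{zaf}.
Col\c{t}oiu \cite{col} proposed to use non-Stein bundles against the singular
Levi problem, and \cite{ko} did so with the C{\oe}ur\'e--Loeb bundle. Here we
use a bundle with a projective compactification along its fibers, which allows
us to make the boundary smooth.

We use Kiselman's minimum principle \cite{kis} in the following form. Let a
plurisubharmonic function on a pseudoconvex domain be invariant, together with
the domain, under real translations in some of the variables, and let the
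fibers in these variables be connected. Then its infimum over these variables
is plurisubharmonic in the others.

\smallskip
{\bf (a)} {\em A bundle with fiber $(\C^*)^2$.}
Let $\Gamma\subset SL_2(\Z)$ be the principal congruence subgroup of level
$3$, and let $\HH$ be the upper half-plane. The quotient $T=\HH/\Gamma$ is a
sphere with four punctures; we regard it as a domain in $\C$. Let $\Gamma$ act
on $\HH\times(\C^2/\Z^2)$ by $(\tau,\xi)\mapsto(\gamma\tau,\xi\gamma^{-1})$,
where $\xi$ is a row vector. The quotient $V\to T$ is a locally trivial bundle
with fiber $(\C^*)^2$.

\begin{lem}\label{noexh}
There is a smoothly bounded domain $T_1\Subset T$ such that $V|_{T_1}$ has no
continuous plurisubharmonic exhaustion function.
\end{lem}

\begin{proof}
Since $T$ has finite hyperbolic area, there is a smoothly bounded domain
$T_2\Subset T$ whose first Dirichlet eigenvalue $\lambda$ is at most $1/8$.
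Let $v>0$ be the eigenfunction, lifted to the inverse image $\HH_2\subset\HH$
of $T_2$. Take $T_2\Subset T_1\Subset T$.

Write $y=\Im\tau$. In the hyperbolic metric,
$\Delta y^{-1/2}=\frac34y^{-1/2}$ and $|\nabla y^{-1/2}|=\frac12y^{-1/2}$.
Hence
\[
\Delta(y^{-1/2}v^2)\ge y^{-1/2}\bigl((\tfrac34-2\lambda)v^2
-2v|\nabla v|+2|\nabla v|^2\bigr)\ge(\tfrac14-2\lambda)y^{-1/2}v^2\ge0 .
\]

Suppose that an exhaustion function exists. Average it over the tori
$\R^2/\Z^2$ and lift it. We get a $\Gamma$-invariant plurisubharmonic function
$\varphi(\tau,\mathbf y)$ of $(\tau,\xi)$, where
$\mathbf y=(y_1,y_2)=\Im\xi$. It is convex and proper in $\mathbf y$. Replacing
$\varphi$ by $e^\varphi$, we may assume that it grows faster than linearly in
$\mathbf y$. Then
\[
u(\tau)=\sup_{\mathbf y}\bigl(y_1-\varphi(\tau,\mathbf y)\bigr)
\]
is finite and has period $3$. It is superharmonic by Kiselman's principle.

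The norm $|y_1\tau+y_2|/\sqrt y$ is $\Gamma$-invariant, and the maximum of
$y_1$ on its unit ball is $y^{-1/2}$. Over $\bar T_2$ the balls of radius $R$
form a compact set. So for every $R\ge0$ there is $C_R$ with
\[
u\ge Ry^{-1/2}-C_R\qquad\hbox{on }\bar\HH_2 .
\]
Let $K>0$. The function $u-Ky^{-1/2}v^2$ is superharmonic and periodic on
$\HH_2$. It is at least $-C_0$ on $\del\HH_2\cap\HH$, and it tends uniformly to
$+\infty$ as $y\to0$. Also, $y$ is bounded above on $\HH_2$. The minimum
principle gives $u\ge Ky^{-1/2}v^2-C_0$. Letting $K\to\infty$ contradicts the
finiteness of $u$.
\end{proof}

{\bf (b)} {\em Compactification.} The map
$\xi\mapsto\xi_1\tau+\xi_2\in\C/(\Z\tau+\Z)$ makes $V$ an affine line bundle
over the universal elliptic curve over $T$. Adding the divisor $H$ at infinity,
we get a $\PP^1$-bundle $\mathcal S\supset V$ over that curve. It is a
three-dimensional manifold, smooth and projective over $T$.

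Fix a domain $T_0$ with $T_1\Subset T_0\Subset T$. Over a neighborhood of
$\bar T_0$ there are a line bundle $A$ on $\mathcal S$ and sections
$f'=(f_0',f_1',\dots)$ which define an immersion of $\mathcal S$ into a
projective space. After a generic linear change, $f_0'$ vanishes identically on
no fiber over $T_0$. For some $m\ge1$ there are sections
$g'=(g_1',g_2',\dots)$ of $A^m$ which generate the ideal of $H$. The form
$dd^c\log(|g'|^2/|f'|^{2m})$ extends smoothly across $H$. So we can fix an
integer $l\ge1$ such that
\begin{equation}\label{pos}
l\,dd^c\log|f'|^2-dd^c\log\bigl(|g'|^2/|f'|^{2m}\bigr)\ge dd^c\log|f'|^2
\end{equation}
on $V|_{T_0}$. Put $k=m+l$ and $M=10k$.

\smallskip
{\bf (c)} {\em An auxiliary curve.} This curve will provide a function of high
degree whose differential on the Zariski tangent space is not zero.

Let $q_1,q_2,q_3$ be generic forms of degree $2M$ in $x_0,x_1,x_2$. They have
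no common zero in $\PP^2$. By Bertini's theorem the curve
$Q=\{q_1q_2=q_3^2\}$ is non-singular. The equations
\[
u_1^2=q_1,\qquad u_2^2=q_2,\qquad u_1u_2=q_3
\]
define an unramified double covering $\tilde Q\to Q$, with involution $\iota$.
The $u_i$ are sections of $\O(M)$ on $\tilde Q$ which are odd under $\iota$.

{\em For $j<M$ every odd section $\sigma$ of $\O(j)$ on $\tilde Q$ is zero.}
Indeed, $\sigma u_1$ and $\sigma^2$ are restrictions of forms $\alpha$ and
$\alpha'$ of degrees $j+M$ and $2j$. The form $\alpha^2-\alpha'q_1$ vanishes on
$Q$ and has degree less than $4M$, so it is zero. Hence the irreducible form
$q_1$ divides $\alpha$. Comparing degrees gives $\alpha=0$, and so $\sigma=0$.
The case $j=0$ shows that $\tilde Q$ is connected.

\smallskip
{\bf (d)} {\em The space and the domain.} On
$Y=\mathcal S|_{T_0}\times\tilde Q$ put $\mathcal L=A\boxtimes\O(1)$ and
\[
f=f'\otimes(x_0,x_1,x_2),\qquad g=g'\otimes x_0^m,\qquad
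P=(f_0')^M\otimes u_1 .
\]
We regard these as holomorphic functions on the total space of
$\mathcal L^{-1}$, homogeneous of degrees $1$, $m$ and $M$ on its fibers.
Let $t$ denote the projection to $T_0$. The map $(t,f)$ is proper to the
product of $T_0$ with a vector space. Its Stein factorization is a normal
Stein space of dimension $5$, obtained by contracting the zero section to a
curve $\Sigma\cong T_0$. Let $X$ be the Stein open subset $\{|f|<1\}$ of this
space.

Take $\beta\in C^\infty(T)$ which is positive and superharmonic on $T_1$ and
non-positive elsewhere. Take $\chi\in C^\infty(T)$ with $\chi\ge0$ and zero
set $\bar T_1$. The function $\mu=\beta(t)|g|^2/|f|^{2m}$ is smooth on $Y$, and
we scale $\beta$ so that $\mu\le1/4$. It is positive exactly on
\[
W=V|_{T_1}\times(\tilde Q\setminus\{x_0=0\}).
\]
Let $Z$ be the $\C^*$-bundle of non-zero vectors of $\mathcal L^{-1}|_W$. On
$Z$ put
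\[
\Psi=\log\frac{|f|^{2k}}{\beta(t)|g|^2}=l\log|f|^2-\log\mu .
\]
By \eqref{pos}, $dd^c\Psi$ dominates the pull-back of the K\"ahler form
$dd^c\log|f|^2$ of $Y$. We define
\[
r=|f|^{2k}-\beta(t)|g|^2+\chi(t)+\epsilon\Re P,\qquad\Omega=\{r<0\}.
\]
Here $\epsilon>0$ is small; in particular $\epsilon|P|\le\frac12|f|^{2k}$ on
$X$. Then
\begin{equation}\label{sand}
\{x\in Z:e^\Psi<1/2\}\subset\Omega\subset\{x\in Z:e^\Psi<2\}.
\end{equation}
On the last set $t\in T_1$ and $|f|^{2l}<1/2$. Hence $\Omega\Subset X$.

\smallskip
{\bf (e)} {\em The boundary outside $\Sigma$.} A zero of $r$ outside $\Sigma$
lies in $Z$ and satisfies $2/3\le e^\Psi\le2$. So $\mu$ is comparable to
$|f|^{2l}$ there. On $Z$ we have
\[
\frac{r}{\beta|g|^2}=e^\Psi-1+\epsilon\,\frac{\Re P}{|f|^{2m}\mu}.
\]
We measure tangent vectors $v$ with a $\C^*$-invariant Hermitian metric,
defined outside the zero section over a neighborhood of $\bar T_1$. Let $v_Y$
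be the image of $v$ in $Y$. The form $\del\Psi$ takes the value $l$ on the
Euler field and has norm $O(1/\mu)$. Therefore, at the zeros in question, the
Levi form of $e^\Psi$ is at least
\[
c\,(|v_Y|^2+|\del\Psi(v)|^2)\ge c'\mu^2|v|^2,
\]
and the radial derivative of $e^\Psi$ is bounded below by a positive constant.
At the same points the gradient and the Levi form of $\Re P/(|f|^{2m}\mu)$ are
\[
O(|f|^{M-2m}\mu^{-3})=O(\mu^2),
\]
because $M-2m\ge10l$. All these constants are independent of $\epsilon$. So for
small $\epsilon$ the set $\{r=0\}\setminus\Sigma$ is a strictly pseudoconvex
hypersurface on which $dr\ne0$.

\smallskip
{\bf (f)} {\em The boundary on $\Sigma$.} On $\Sigma$ we have $r=\chi(t)$. So
the zeros of $r$ on $\Sigma$ are the points $p$ with $t(p)\in\bar T_1$, and
they belong to $\del\Omega$ by \eqref{sand}. At such a point
$dr(p)=\epsilon\Re dP(p)$. We must show that $P\notin\mathfrak m_p^2$.

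The involution $\iota$ acts on $X$ and fixes $p$. An odd element of
$\mathfrak m_p^2$ is a sum of products of an even element and an odd element of
$\mathfrak m_p$. Expand the factors into homogeneous parts. By (c), the odd
factor has no part of degree less than $M$. The part of degree $0$ of the even
factor is a function of $t$ which vanishes at $t(p)$. So the part of degree $M$
of the sum vanishes identically over $t(p)$. But $P$ is odd, is homogeneous of
degree $M$, and does not vanish identically over $t(p)$. Hence
$P\notin\mathfrak m_p^2$. This proves property 1.

\smallskip
{\bf (g)} {\em $\Omega$ is locally Stein.} Let $B\subset T_0$ be a disk. Then
$Z|_B$ is a $\C^*$-bundle over the Stein manifold
\[
(B\cap T_1)\times(\C^*)^2\times(\tilde Q\setminus\{x_0=0\}),
\]
so it is Stein. By (e), the open set $\Omega\cap t^{-1}(B)$ is locally
pseudoconvex in $Z|_B$. It is therefore Stein, by the theorem of Docquier and
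Grauert \cite{dg}. With (e), this proves property 2.

\smallskip
{\bf (h)} {\em $\Omega$ is not Stein.} Suppose that it is. Since $\Psi$ is
plurisubharmonic, the subset $\{e^\Psi<1/2\}$ of $\Omega$ is Stein as well.
Restricting it to one point of $\tilde Q\setminus\{x_0=0\}$, we get a Stein
manifold which is a bundle of punctured disks over $V|_{T_1}$. Take a smooth
plurisubharmonic exhaustion function on it, invariant under rotation of the
disks. Its minimum along the disks is a continuous exhaustion function of
$V|_{T_1}$. This minimum is plurisubharmonic by Kiselman's principle, applied
in a logarithmic fiber coordinate. This contradicts Lemma \ref{noexh}. \qed

\end{document}
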